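\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathrm{B}}
\newcommand{\bd}{\bar\delta}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\title[The Faber--Krahn inequality for polylaplacians]{The Faber--Krahn inequality for polylaplacians of every order on simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every integer $m\geq3$, the disk is the only minimizer of the first Dirichlet eigenvalue of $(-\Delta)^m$ among simply connected planar domains of given area. This extends to all orders, in this class, the theorems of Faber and Krahn ($m=1$) and of Nadirashvili ($m=2$). Nothing is assumed on the regularity of the boundary or on the sign of the eigenfunction, and the inequality holds with a remainder.
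\end{abstract}

\maketitle

\section{Introduction}

For $s>0$, the operator $(-\Delta)^s$ in $\R^d$ is the Fourier multiplier with symbol $|\xi|^{2s}$, and its energy is
\[
\cE_s(u,u)=\int_{\R^d}|\xi|^{2s}|\mathcal Fu(\xi)|^2\,d\xi .
\]
Its first Dirichlet eigenvalue on an open set $\Omega$ of finite measure is
\[
\lambda_s(\Omega)=\inf\big\{\cE_s(u,u):\ u\in C_c^\infty(\Omega;\R),\ \|u\|_{L^2(\Omega)}=1\big\}.
\]
When $s=m$ is an integer the operator is called a \emph{polylaplacian}. On a smooth domain, the boundary conditions then say that $u$ vanishes together with its derivatives of order less than $m$.

Let $\Omega^*$ be a ball with the measure of $\Omega$. The \emph{Faber--Krahn inequality} is the statement
\begin{equation}\label{FK}
\lambda_s(\Omega)\geq\lambda_s(\Omega^*).
\end{equation}
For $s\leq1$ it is a consequence of the P\'olya--Szeg\H o inequality. For $s>1$ this route is closed. Abatangelo and Jarohs \cite{AJ} showed that symmetrization can increase the energy as soon as $s$ exceeds $1$, and that first eigenfunctions can change sign; for $s=2$ the latter happens even on a square \cite{Co}. They nevertheless proved \eqref{FK} for all $s>1$ when $d=1$. This raises the question of whether the ball remains optimal for all orders when $d\geq2$.

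The case $s=2$ is Rayleigh's conjecture on the clamped plate, which dates from 1877. Szeg\H o \cite{Sz} proved it for domains whose first eigenfunction has one sign. Building on work of Talenti \cite{Ta}, Nadirashvili \cite{Na} settled it for $d=2$, and Ashbaugh and Benguria \cite{AB} for $d=2,3$. A simpler planar proof is given in \cite{BuL}. Proofs for $d=4,5$ \cite{Su,DSZ1} and for $d\geq6$ \cite{DSZ2} have appeared very recently. These arguments either regard $u$ as the solution of a Poisson equation or transform the pair $(u,\nabla u)$, and so they are tied to the fourth order.

Much less is available for $m\geq3$. Balls are critical for the volume-constrained problem \cite{BL}, and an open minimizer exists in low dimensions \cite{Le}. To our knowledge, \eqref{FK} has been open even for $(-\Delta)^3$ on convex planar domains.

Here we treat all integer orders on simply connected planar domains. For such a domain let $r_\Omega$ be the largest value of the conformal radius, and put
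\begin{equation}\label{deficit}
\delta(\Omega)=\frac{|\Omega|}{\pi r_\Omega^2}-1 .
\end{equation}
This number is nonnegative and vanishes only for disks. Our results are the following.
\begin{itemize}
\item For every $m\geq3$ there is $C_m>0$ such that
\[
\lambda_m(\Omega)\geq\big(1+C_m\,\delta(\Omega)\big)\,\lambda_m(\Omega^*)
\]
for all simply connected domains $\Omega\subset\R^2$ of finite area, see Theorem~\ref{thm:main}.
\item A clamped function is bounded pointwise in terms of its energy and of the conformal radius, see Lemma~\ref{lem:point}. This is enough when $\delta(\Omega)$ exceeds an explicit threshold, see Proposition~\ref{prop:far}.
\item In conformal coordinates, and after division by a suitable weight, the angular Fourier modes of $u$ are obtained from those of its $m$-th complex derivative through a \emph{triangular} system whose diagonal is that of the disk, see Lemma~\ref{lem:triang}. This gives a bound which is exact for the disk and is effective up to the same threshold, see Proposition~\ref{prop:near}.
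\end{itemize}
We do not prove \eqref{FK} for domains with holes, for non-integer $s$, or for $d\geq3$.

The use of the Taylor coefficients of a conformal map in isoperimetric problems goes back to Carleman \cite{Ca} and to P\'olya and Szeg\H o \cite{PS}. Our way of estimating powers of a series is that of Carleman and Burbea \cite{Bu}. We also use the classical area theorem and a monotonicity theorem of Kulikov \cite{Ku}. All numerical constants below come from explicit elementary expressions.

\section{Notation and preliminaries about conformal maps}

Throughout, $m\geq3$ is an integer and
\[
p=m-1,\qquad \kappa=\sqrt{p(2p+1)} .
\]
We write $\D$ for the unit disk, $dA=dx\,dy/\pi$, and $\partial=\frac12(\partial_x-i\partial_y)$, so that $\cE_m(u,u)=4^m\int|\partial^mu|^2\,dx\,dy$. The norms of $L^2(\D,dA)$ and of $L^2(0,1)$ are both denoted by $\|\cdot\|$. The mean of $f$ on the circle $z=\sqrt t\,e^{i\vartheta}$ is $\langle f\rangle_t$, so that $\int_\D f\,dA=\int_0^1\langle f\rangle_t\,dt$. The Beta function is $\B$, and $[f]_n$ is the $n$-th coefficient of a power series $f$. For $f$ holomorphic in $\D$,
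\begin{equation}\label{bergman}
(2p+1)\int_\D|f|^2(1-|z|^2)^{2p}\,dA=\sum_{n\geq0}\omega_n|[f]_n|^2,\qquad \omega_n=\binom{n+2m-1}{n}^{-1}.
\end{equation}

We shall often use two forms of the Cauchy--Schwarz inequality. First, let $\alpha_i,D_i$ be power series with nonnegative coefficients. If $|[f_i]_k|^2\leq[\alpha_i]_k[D_i]_k$ for all $i$ and $k$, then
\begin{equation}\label{cs1}
|[f_1\cdots f_j]_n|^2\leq[\alpha_1\cdots\alpha_j]_n\,[D_1\cdots D_j]_n .
\end{equation}
Second, if $|z_j|^2\leq a_jb_j$ with $a_j,b_j\geq0$, and if $\Lambda_j>0$, then
\begin{equation}\label{cs2}
\Big|\sum_jz_j\Big|^2\leq\Big(\sum_j\frac{a_j}{\Lambda_j}\Big)\Big(\sum_j\Lambda_jb_j\Big).
\end{equation}

Let $\Omega\subset\C$ be a simply connected domain of finite area and let $F:\D\to\Omega$ be a conformal bijection. Since $F'\in L^2(\D)$, the conformal radius $(1-|z|^2)|F'(z)|$ tends to $0$ as $|z|\to1$, and hence it has a maximum $r_\Omega$. After a similarity of $\Omega$ and an automorphism of $\D$, we may assume from now on that
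\begin{equation}\label{norm}
F(0)=0,\qquad F'(0)=1,\qquad(1-|z|^2)|F'(z)|\leq1\quad\text{in }\D .
\end{equation}
Expanding the last inequality at the origin gives $F''(0)=0$ and $|F'''(0)|\leq2$. We can therefore write
\[
F=zq,\qquad q=1+\phi,\qquad \phi=\sum_{k\geq2}c_kz^k,\qquad F'=1+g,\qquad |c_2|\leq\tfrac13 .
\]
The function $q$ has no zeros. The area of $\Omega$ is $\pi(1+\delta)$, where
\[
\delta=\sum_{k\geq2}\delta_k,\qquad\delta_k=(k+1)|c_k|^2 .
\]
Thus $\delta$ is the number in \eqref{deficit}, and $\delta=0$ only if $F(z)=z$.

\begin{lemma}\label{lem:area}
The function $h=1/F-1/z=\sum_{k\geq1}h_kz^k$ satisfies
\[
\sum_{k\geq1}k|h_k|^2\leq\eps:=\frac{\delta}{1+\delta}.
\]
\end{lemma}

\begin{proof}
By the area theorem \cite[Chapter 2]{Du}, the set omitted by $1/F$ has area $\pi(1-\sum k|h_k|^2)$. This area equals $\int_{\C\setminus\Omega}|\zeta|^{-4}\,dx\,dy$. The integral does not increase if $\Omega$ is replaced by the centred disk of the same area, and it then equals $\pi/(1+\delta)$.
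\end{proof}

Finally, we introduce the zero-free holomorphic functions
\[
W=F'q^{2p},\qquad N=(F'/q^2)^p=(1-z^2h')^p,\qquad M=WN=(F')^m
\]
and, for $a,b\in\D$,
\begin{equation}\label{X}
F[a,b]=\frac{F(a)-F(b)}{a-b},\qquad X(a,b)=\frac{F[a,b]}{q(a)q(b)}=1-ab\,\frac{h(a)-h(b)}{a-b}.
\end{equation}

\section{Two consequences of the Cauchy--Pompeiu formula}

To a real $u\in C_c^\infty(\Omega)$ we associate the functions on $\D$
\[
v=\frac{u\circ F}{|q|^{2p}},\qquad
w=\frac{(-1)^m}{\kappa\,p!}\,e^{im\vartheta}\Big(\frac q{\bar q}\Big)^pF'\cdot(\partial^mu)\circ F .
\]
It is important that $v$ is real. Since $\int_\Omega u^2=\pi\|Wv\|^2$ and $\cE_m(u,u)=\pi4^m(\kappa\,p!)^2\|w\|^2$, we have
\begin{equation}\label{mu}
\mu(\Omega):=\frac{4^m(\kappa\,p!)^2}{\lambda_m(\Omega)}=\sup\big\{\|Wv\|^2:\ u\in C_c^\infty(\Omega;\R),\ \|w\|=1\big\}.
\end{equation}
By scaling, \eqref{FK} amounts to $\mu(\Omega)\leq\mu(\D)(1+\delta)^m$.

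The function $\zeta^p/(\pi\,p!\,\bar\zeta)$ is a fundamental solution of $\partial^m$, and $\partial^m$ commutes with multiplication by antiholomorphic functions. Fix $b\in\D$ and a holomorphic function $\chi$ on $\D$. We apply the resulting Cauchy--Pompeiu formula to the product of $u$ and the function $F(a)\mapsto\overline{\chi(a)F[a,b]/F'(a)}$. After a change of variables we obtain
\begin{equation}\label{CP}
u(F(b))\,\overline{\chi(b)}=\frac1{p!}\int_\D\frac{(F(b)-F(a))^p}{\bar b-\bar a}\,\overline{\chi(a)}\,F'(a)\,(\partial^mu)(F(a))\,dA(a).
\end{equation}
We shall make two different choices of $\chi$.

\subsection{A pointwise bound}

\begin{lemma}\label{lem:point}
If $\|w\|=1$, then $v^2\leq(2p+1)(1-|z|^2)^{2p}|N|^2$ in $\D$. Consequently
\[
\mu(\Omega)\leq J_m:=(2m-1)\int_\D|F'|^{2m}(1-|z|^2)^{2m-2}\,dA=\sum_{n\geq0}\omega_n|[M]_n|^2 .
\]
\end{lemma}

\begin{proof}
With $\chi(a)=F[a,b]^{-p}(1-\bar ba)^{-m}$, formula \eqref{CP} gives
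\[
|u(F(b))|\leq\kappa\,|F'(b)|^p(1-|b|^2)^m\int_\D\frac{|a-b|^{p-1}}{|1-\bar ba|^{p+1}}\,|w(a)|\,dA(a).
\]
The substitution $z=(a-b)/(1-\bar ba)$ shows that the squared $L^2$ norm of the fraction is $1/(p(1-|b|^2)^2)$. The Cauchy--Schwarz inequality now yields the first claim, and the second follows from \eqref{mu}.
\end{proof}

\subsection{A triangular system}

For $\ell\geq0$ let $v_\ell(t)=\langle ve^{i\ell\vartheta}\rangle_t$ and $w_\ell(t)=\langle we^{i\ell\vartheta}\rangle_t$. For $0<t<\tau<1$ we write $\rho=t/\tau$ and define
\[
k_\ell(t,\tau)=\kappa(1-\rho)^p\rho^{\ell/2}\tau^{(p-1)/2},\qquad T_\ell f(t)=\int_t^1k_\ell(t,\tau)f(\tau)\,d\tau .
\]
Since $k_\ell^2\,dt\,d\tau=\kappa^2(1-\rho)^{2p}\rho^\ell\tau^p\,d\rho\,d\tau$, we have
\begin{equation}\label{gamma}
\gamma_{\ell,n}:=\iint k_\ell^2\,t^n\,dt\,d\tau=\frac{\kappa^2\,\B(n+\ell+1,2p+1)}{m+n},\qquad\gamma_{0,0}=\frac pm,\quad\gamma_{1,0}=\frac p{2m^2}.
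\end{equation}
In particular $\|T_\ell\|^2\leq\gamma_{\ell,0}$, and $\gamma_{\ell,0}$ decreases with $\ell$. By \eqref{X} we can expand
\[
X(a,\rho a)^p=1+\sum_{n\geq2}Y_n(\rho)\,a^n ,
\]
and we put
\begin{equation}\label{eta}
\eta_\ell^2=\kappa^2\int_0^1(1-\rho)^{2p}\rho^\ell\,\Sigma(\rho)\,d\rho,\qquad\Sigma(\rho)=\sum_{n\geq2}\frac{|Y_n(\rho)|^2}{m+n}.
\end{equation}

\begin{lemma}\label{lem:triang}
For every $\ell\geq0$,
\[
\|v_\ell-T_\ell w_\ell\|^2\leq\eta_\ell^2\sum_{j\geq\ell+2}\|w_j\|^2 .
\]
\end{lemma}

\begin{proof}
With $\chi=q^{-p}$, formula \eqref{CP} becomes
\[
v(b)=(-1)^m\kappa\int_\D\frac{(b-a)^pX(a,b)^p}{\bar b-\bar a}\Big(\frac{|a|}a\Big)^mw(a)\,dA(a).
\]
Let $\tau=|a|^2\neq t$. If $\Psi$ is holomorphic in $\D$, the mean of $\Psi(b)/(\bar b-\bar a)$ on $|b|^2=t$ is
\[
\frac1{2\pi i}\oint_{|b|^2=t}\frac{\Psi(b)}{t-\bar ab}\,db=
\begin{cases}-\Psi(\rho a)/\bar a&\text{if }\tau>t,\\0&\text{if }\tau<t.\end{cases}
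\]
We take $\Psi(b)=(b-a)^pX(a,b)^p(b/\sqrt t)^\ell$. Fubini's theorem applies, because $w$ is bounded and compactly supported in $\D$. We find
\[
v_\ell(t)=\int_t^1k_\ell(t,\tau)\Big(w_\ell(\tau)+\sum_{n\geq2}Y_n(\rho)\,\tau^{n/2}w_{\ell+n}(\tau)\Big)d\tau .
\]
The claim follows from the Cauchy--Schwarz inequality in $(\tau,n)$.
\end{proof}

\begin{lemma}\label{lem:mu0}
The number $\mu_0=\|T_0\|^2$ satisfies $\mu_0\leq\mu(\D)$. Moreover,
\[
\mu_0\geq0.6435\quad\text{if }m=3,\qquad\qquad\mu_0\geq1-\frac{13}{12m}\geq\frac{35}{48}\quad\text{if }m\geq4 .
\]
\end{lemma}

\begin{proof}
We have $k_0=\kappa(\tau-t)^p\tau^{-m/2}$. By Taylor's formula, $\varphi=T_0f$ is the function which vanishes to order $m$ at $1$ and satisfies $t^{m/2}\varphi^{(m)}=(-1)^m\kappa\,p!\,f$. If $f\in C_c^\infty(0,1)$ is real, then $u(z)=\varphi(|z|^2)$ lies in $C_c^\infty(\D)$ and $\partial^mu=\bar z^m\varphi^{(m)}(|z|^2)$. Hence $\|T_0f\|^2\leq\mu(\D)\|f\|^2$, and the first claim follows by density.

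The choice $\varphi=(1-t)^m$ gives
\[
\mu_0\geq\frac{(m^2-1)(2m-1)}{m^2(2m+1)}=1-\frac1m\Big(1+\frac{m-1}{m(2m+1)}\Big),
\]
which settles $m\geq4$. For $m=3$ we take $\varphi=(1-t)^3+\frac15(1-t)^4$. Then $\|\varphi\|^2=\frac17+\frac1{20}+\frac1{225}$ and $\|f\|^2=0.3066$, and the quotient exceeds $0.6435$.
\end{proof}

\section{Domains far from the disk}

\begin{lemma}\label{lem:kulikov}
The sequence $(J_j-1)/j$, $j\geq1$, is nonincreasing. In particular $J_m\leq1+m\delta$.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 2.1]{Ku}. Let $f$ be holomorphic in $\D$, and suppose that $U=(1-|z|^2)|f|$ tends to $0$ uniformly as $|z|\to1$. Let $\nu(x)$ be the measure of $\{U>x\}$ with respect to $(1-|z|^2)^{-2}dA$. Then $G(x)=x(\nu(x)+1)$ is nonincreasing on $(0,\max U)$.

We take $f=F'$, so that $\max U=1$ by \eqref{norm}. The layer cake formula gives $J_j=2j(2j-1)\int_0^1x^{2j-1}\nu(x)\,dx$, that is,
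\[
\frac{J_j-1}{2j}+1=\int_0^1G\big(y^{1/(2j-1)}\big)\,dy .
\]
The right-hand side is nonincreasing in $j$. Finally, $J_1=1+\delta$.
\end{proof}

\begin{lemma}\label{lem:J}
Let $D(z)=\sum_{k\geq2}\delta_kz^k$. If $m=3$, then
\begin{gather}
J_3\leq1+\tfrac97\delta+\tfrac98\delta^2+\delta^3,\label{J3}\\
\omega_n|[M]_n|^2\leq\big[\tfrac25D+\tfrac32D^2+D^3\big]_n\qquad\text{for }n\geq6.\label{J3high}
\end{gather}
If $m\geq4$, then
\begin{equation}\label{Jm}
J_m\leq1+m\Big(\tfrac13\delta_2+\tfrac2{15}(\delta-\delta_2)+\tfrac12\delta^2+\delta^3+\tfrac14\delta^4\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=(1-z)^{-2}-1-2z$. Then $|[g^j]_n|^2\leq[\alpha^j]_n[D^j]_n$ by \eqref{cs1}. For $n\geq4$, expanding the powers of $\alpha$ gives
\[
[\alpha]_n=n+1,\qquad[\alpha^2]_n=\frac{n^3+6n^2-25n-6}6,\qquad[\alpha^3]_n=\binom{n+5}5-\frac32(n^3+4n^2-13n+8).
\]

Let $m=3$ and $n\geq4$. By \eqref{cs2}, we have $\omega_n|[M]_n|^2\leq[\Lambda_1D+\Lambda_2D^2+D^3]_n$ whenever
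\[
\binom{n+5}5-\frac{9[\alpha]_n}{\Lambda_1}-\frac{9[\alpha^2]_n}{\Lambda_2}-[\alpha^3]_n\geq0 .
\]
For $(\Lambda_1,\Lambda_2)=(\frac25,\frac32)$ the left-hand side is $\frac12(n^3-34n-9)$, which proves \eqref{J3high}. For $(\frac97,\frac98)$ it is $\frac16(n^3-12n^2+41n+78)>0$. The terms $n=2,3$ of $J_3$ are $\frac97\delta_2$ and $\frac9{14}\delta_3$, so \eqref{J3} follows.

By Lemma~\ref{lem:kulikov} it is enough to prove \eqref{Jm} for $m=4$. The terms $n=2,3$ of $J_4$ are $\frac43\delta_2$ and $\frac8{15}\delta_3$. For $n\geq4$, by \eqref{cs2}, the $n$-th term is at most $[\frac12D+2D^2+4D^3+D^4]_n$ provided that
\[
[32\alpha+18\alpha^2+4\alpha^3+\alpha^4]_n\leq\binom{n+7}7=[(1+2z+\alpha)^4]_n .
\]
For $n=4,5$ this reads $322\leq330$ and $624\leq792$. For $n\geq6$ we expand the right-hand side in powers of $\alpha$. We have $4[(1+2z)^3\alpha]_n=108(n-1)\geq32[\alpha]_n$. We also have $6[(1+2z)^2\alpha^2]_n\geq18[\alpha^2]_n$, because $2[\alpha^2]_{n-1}-[\alpha^2]_n=\frac16(n^3-43n+54)>0$.
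\end{proof}

The threshold between the two parts of the proof is
\[
\delta^*=\frac25\quad(m=3),\qquad\delta^*=\frac3{20}\quad(m=4),\qquad\delta^*=\frac{13}{m(8m-13)}\quad(m\geq5).
\]

\begin{proposition}\label{prop:far}
There is $C_m>0$ such that $(1+C_m\delta)\,\mu(\Omega)\leq\mu_0(1+\delta)^m$ whenever $\delta\geq\delta^*$.
\end{proposition}

\begin{proof}
Let $\Phi(\delta)$ be the smaller of $1+m\delta$ and the right-hand side of \eqref{J3} or \eqref{Jm}, with $\delta_2$ replaced by $\delta$. Then $\mu(\Omega)\leq\Phi(\delta)$ by Lemma~\ref{lem:point}. The quotient $(1+\delta)^m/\Phi(\delta)$ is continuous and grows superlinearly. It therefore suffices to show that the inequality $\Phi(\delta)\geq\mu_0(1+\delta)^m$ forces $\delta<\delta^*$.

Let $m=3$. The bound $1+3\delta$ excludes $\delta\geq1$. The function $0.6435(1+\delta)^3-1-\frac97\delta-\frac98\delta^2-\delta^3$ increases on $[0,1]$ and exceeds $0.007$ at $\frac25$. This excludes $\frac25\leq\delta\leq1$.

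Let $m\geq4$. From $1+m\delta\geq\frac{35}{48}(1+m\delta+\frac38m^2\delta^2)$ we get $m\delta<1.64$, so $\delta<0.41$. Since $\mu_0\binom m2\geq\frac{35}{32}m$, the second bound gives
\[
\big(\mu_0-\tfrac13\big)m\delta+m\delta^2\big(\tfrac{19}{32}-\delta-\tfrac14\delta^2\big)\leq1-\mu_0 .
\]
The last bracket is positive, so Lemma~\ref{lem:mu0} yields $\delta<13/(m(8m-13))$. For $m=4$ the bracket is then at least $0.415$. Hence $\frac{19}{12}\delta+1.66\,\delta^2\leq\frac{13}{48}$, which implies $\delta<\frac3{20}$.
\end{proof}

\section{The Faber--Krahn inequality}

\subsection{Domains below the threshold}

We need some quantities that depend only on $F$. The first two are
\begin{gather*}
E=(2p+1)\int_\D\big(|M|-|N|\big)^2(1-|z|^2)^{2p}\,dA,\\
R^2=\Gamma+\eta^2,\qquad\text{where}\qquad\Gamma=2\sum_{j\geq1}\gamma_{2j,0},\qquad\eta^2=\eta_0^2+2\sum_{\ell\geq1}\eta_\ell^2 .
\end{gather*}
For $\ell=0,1$ we write $\|f\|_{(\ell)}^2=\iint k_\ell^2\,\langle|f|^2\rangle_t\,dt\,d\tau$ and put
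\[
S_\ell=\big\||W|-1\big\|_{(\ell)}^2,\qquad P_\ell=\|g\|_{(\ell)}^2+\|q^{2p}-1\|_{(\ell)}^2 .
\]
Let $\bd=\delta$ if $m=3,4$, and $\bd=m\delta$ if $m\geq5$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:constants}
Let $\delta\leq\delta^*$. Then
\begin{equation}\label{E}
E\leq0.492\,\delta+\tfrac32\delta^2+\delta^3\quad(m=3),\qquad E\leq\big(\tfrac m3-0.53\big)\delta+\tfrac23m\delta^2\quad(m\geq4),
\end{equation}
and the following upper bounds hold:
\[
\begin{array}{c|c|ccc|cccc}
m&\bd&\eta_0^2&\eta_1^2&R^2&S_0&S_1&P_0&P_1\\\hline
3&0.4&0.079\bd&0.0382\bd&0.102+0.143\bd&0.279\bd&0.138\bd&0.173\bd&0.069\bd\\
4&0.15&0.29\bd&0.11\bd&0.053+0.64\bd&0.464\bd&0.205\bd&0.262\bd&0.092\bd\\
\geq5&0.482&0.08\bd&0.033\bd&0.04+0.19\bd&0.079\bd&0.026\bd&0.079\bd&0.026\bd
\end{array}
\]
\end{lemma}

\begin{lemma}\label{lem:form}
Let $\delta\leq\delta^*$ and $\|w\|=1$. Put $x_0=\|w_0\|$, $x_1=\|w_1\|$ and $y^2=\sum_{\ell\geq2}\|w_\ell\|^2$, so that $x_0^2+x_1^2+y^2\leq1$. Then
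\[
\|Wv\|^2\leq\mu_0x_0^2+Kx_1^2+\big(\sqrt{P_0}\,x_0+2\sqrt{P_1}\,x_1\big)^2+2L_0x_0y+2L_1x_1y+\big(\sqrt E+Ry\big)^2,
\]
where
\[
K=\frac p{m^2}+\frac{2p}{3m(m+1)},\qquad L_0=\sqrt{\frac pm}\,\eta_0+R\sqrt{S_0},\qquad L_1=\frac{\sqrt{2p}}m\,\eta_1+2R\sqrt{S_1}.
\]
\end{lemma}

\begin{proof}
Let $f_0=\Re T_0w_0$ and $f_1=T_1w_1$, and split
\[
v=v^\circ+r,\qquad v^\circ=f_0+f_1e^{-i\vartheta}+\bar f_1e^{i\vartheta}.
\]
For even $\ell\geq2$, Lemma~\ref{lem:triang} gives
\[
\big(\|v_\ell\|^2+\|v_{\ell+1}\|^2\big)^{1/2}\leq\gamma_{\ell,0}^{1/2}\big(\|w_\ell\|^2+\|w_{\ell+1}\|^2\big)^{1/2}+\big(\eta_\ell^2+\eta_{\ell+1}^2\big)^{1/2}\Big(\sum_{j\geq\ell+2}\|w_j\|^2\Big)^{1/2},
\]
and the right-hand side is at most $(\gamma_{\ell,0}+\eta_\ell^2+\eta_{\ell+1}^2)^{1/2}y$. The same lemma gives $\|v_\ell-f_\ell\|\leq\eta_\ell y$ for $\ell=0,1$. As $v$ is real, its modes of negative index are the conjugates of the $v_\ell$. Hence $\|r\|\leq Ry$ and
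\begin{equation}\label{t1}
\|v\|^2\leq\mu_0x_0^2+2\gamma_{1,0}x_1^2+2\sqrt{\gamma_{0,0}}\,\eta_0x_0y+4\sqrt{\gamma_{1,0}}\,\eta_1x_1y+R^2y^2 .
\end{equation}

Next, let $V=(|W|-1)v$. Since $v^2-(v^\circ)^2=r(v+v^\circ)$, we have
\begin{equation}\label{split}
|W|^2v^2=v^2+V^2+2Vr+2(|W|-1)v^\circ r+2(|W|-1)(v^\circ)^2 .
\end{equation}
Lemma~\ref{lem:point} gives $\|V\|^2\leq E$. Moreover, $|v^\circ|\leq|f_0|+2|f_1|$ and $|f_\ell(t)|^2\leq x_\ell^2\int_t^1k_\ell^2\,d\tau$. Therefore
\begin{equation}\label{t2}
\int_\D\big(V^2+2Vr+2(|W|-1)v^\circ r\big)\,dA\leq E+2Ry\big(\sqrt E+\sqrt{S_0}\,x_0+2\sqrt{S_1}\,x_1\big).
\end{equation}
For the last term of \eqref{split} we use
\[
2(|W|-1)\leq|F'|^2+|q|^{4p}-2=2\Re(g+q^{2p}-1)+|g|^2+|q^{2p}-1|^2 .
\]
Here $g+q^{2p}-1=(2m+1)c_2z^2+O(z^3)$, while $(v^\circ)^2$ is a trigonometric polynomial of degree at most $2$ in $\vartheta$. It follows that
\begin{equation}\label{t3}
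2\int_\D(|W|-1)(v^\circ)^2\,dA\leq2(2m+1)|c_2|\,\gamma_{1,1}x_1^2+\big(\sqrt{P_0}\,x_0+2\sqrt{P_1}\,x_1\big)^2 .
\end{equation}
We add \eqref{t1}, \eqref{t2} and \eqref{t3}, and we use $|c_2|\leq\frac13$ and $\gamma_{1,1}=p/(m(m+1)(2m+1))$.
\end{proof}

\begin{proposition}\label{prop:near}
If $\delta\leq\delta^*$, then $\mu(\Omega)\leq\mu_0(1+\delta)^m-\delta/50$.
\end{proposition}

\begin{proof}
Let $\theta,\theta_0,\theta_1>0$. By Lemma~\ref{lem:form} and Young's inequality,
\[
\|Wv\|^2\leq(1+\theta)E+A_0x_0^2+A_1x_1^2+A_2y^2,
\]
where
\[
A_0=\mu_0+\frac75P_0+\frac{L_0^2}{\theta_0},\qquad A_1=K+\theta_1+14P_1,\qquad A_2=\Big(1+\frac1\theta\Big)R^2+\theta_0+\frac{L_1^2}{\theta_1}.
\]
The left part of the next table lists upper bounds that follow from Lemma~\ref{lem:constants}. The right part lists our choice of parameters.
\[
\begin{array}{c|cccc|ccc}
m&K&R&L_0^2&L_1^2&\theta&\theta_0&\theta_1\\\hline
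3&1/3&0.4&0.195\bd&0.183\bd&0.4&0.25&0.31\\
4&0.288&0.387&0.533\bd&0.307\bd&0.6&0.45&0.44\\
\geq5&0.25&0.363&0.149\bd&0.049\bd&0.5&0.5&0.5
\end{array}
\]
This gives the following upper bounds for $A_0,A_1,A_2$.
\[
\begin{array}{c|ccc|c}
m&A_0&A_1&A_2&C\\\hline
3&\mu_0+1.023\bd&0.6434+0.966\bd&0.607+1.091\bd&1.03\\
4&\mu_0+1.552\bd&0.728+1.288\bd&0.592+2.405\bd&1.56\\
\geq5&\mu_0+0.409\bd&0.75+0.364\bd&0.62+0.668\bd&0.41
\end{array}
\]
In the three rows, $\mu_0$ is at least $0.6435$, $0.729$ and $0.783$ respectively. Each of the bounds is affine in $\bd$, and at both ends of the range of $\bd$ it is at most $\mu_0+C\bd$, with $C$ as in the last column. Thus
\[
\mu(\Omega)\leq\mu_0+C\bd+(1+\theta)E .
\]
For $m=3$, inequality \eqref{E} now gives
\[
\mu_0(1+\delta)^3-\mu(\Omega)\geq\delta\,\big(0.2117-0.1695\,\delta-0.7565\,\delta^2\big)\geq0.022\,\delta .
\]
For $m\geq4$ we have $\mu_0(1+\delta)^m-\mu_0\geq(m-\frac{13}{12})\delta+\frac{35}{32}m\delta^2$. On the other hand, by \eqref{E},
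\[
\mu(\Omega)-\mu_0\leq
\begin{cases}2.85\,\delta+\frac{16}{15}m\delta^2&\text{if }m=4,\\(0.91m-0.795)\,\delta+m\delta^2&\text{if }m\geq5.\end{cases}
\]
The difference is at least $\delta/50$ in both cases.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
For every integer $m\geq3$ there is $C_m>0$ such that every simply connected domain $\Omega\subset\R^2$ of finite area satisfies
\[
\lambda_m(\Omega)\geq\big(1+C_m\,\delta(\Omega)\big)\,\lambda_m(\Omega^*).
\]
In particular $\lambda_m(\Omega)\geq\lambda_m(\Omega^*)$, with equality if and only if $\Omega$ is a disk.
\end{theorem}

\begin{proof}
The statement is invariant under similarities, so we may assume \eqref{norm}. By \eqref{mu} and Lemma~\ref{lem:mu0},
\[
\frac{\lambda_m(\Omega)}{\lambda_m(\Omega^*)}=\frac{\mu(\D)(1+\delta)^m}{\mu(\Omega)}\geq\frac{\mu_0(1+\delta)^m}{\mu(\Omega)} .
\]
If $\delta\geq\delta^*$ we apply Proposition~\ref{prop:far}. If $\delta\leq\delta^*$, Proposition~\ref{prop:near} shows that the last quotient is at least $1+\delta/(50\mu_0(1+\delta^*)^m)$.
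\end{proof}

\begin{remark}
Since $(-\Delta)^m$ is local, \eqref{FK} also holds for every planar open set of finite area whose components are simply connected.
\end{remark}

\appendix

\section{Estimates on Taylor coefficients}\label{app}

We prove the bounds of Lemma~\ref{lem:constants} in three groups. The assumption $\delta\leq\delta^*$ gives the stated range of $\bd$, and also
\begin{equation}\label{ranges}
\begin{gathered}
\eps\leq\tfrac27\quad(m=3),\qquad\eps\leq\tfrac3{23}\quad(m=4),\qquad p^2\delta\leq\tfrac{13}8\quad(m\geq4),\\
\delta\leq0.0963,\qquad\eps\leq0.0879,\qquad p\eps\leq0.352\quad(m\geq5).
\end{gathered}
\end{equation}
Note that $\eps+\eps^2\leq\delta$. For $1\leq j\leq p$ let
\[
\beta_j=(2p+1)\binom pj^2\B(2j+1,2p-2j+2).
\]
Then $\beta_1=\frac p{2m}$ and $\beta_{j+1}=\frac{2j+1}{2j+2}\cdot\frac{2p-2j}{2p-2j+1}\,\beta_j$. Hence $\beta_j\leq\frac38$ for $j\geq2$. For $m=4$ we have $(\beta_1,\beta_2,\beta_3)=(\frac38,\frac9{40},\frac18)$.

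\begin{proof}[Proof of \eqref{E}]
By \eqref{bergman},
\[
E=\sum_{n\geq2}E_n,\qquad E_n=\omega_n\Big(|[M]_n|^2+|[N]_n|^2-2\big|[\sqrt{MN}]_n\big|^2\Big).
\]
For $n=2,3$ we have $[M]_n=m(n+1)c_n$ and $[N]_n=p(n-1)c_n$, and $[\sqrt{MN}]_n$ is the average of these two numbers. For the tail of $N=(1-z^2h')^p$ we use Lemma~\ref{lem:area}, inequality \eqref{cs1} with $\alpha_i=z^2/(1-z)^2$, and Minkowski's inequality:
\begin{equation}\label{tail}
\sum_{n\geq n_0}\omega_n|[N]_n|^2\leq\Big(\sum_{j=1}^p\sqrt{b_j\eps^j}\Big)^2,\qquad b_j=\binom pj^2\sup_{n\geq n_0}\omega_n\binom{n-1}{2j-1}.
\end{equation}
The sequence under the supremum increases until $n\geq m(2j-1)/(m-j)$ and is nonincreasing from then on.

\emph{The case $m=3$.} Here $E_2=\frac7{18}\delta_2$ and $E_3=\frac17\delta_3$. The fourth coefficients of $M$, $N$ and $\sqrt{MN}$ are $15c_4+27c_2^2$, $6c_4-5c_2^2$ and $\frac{21}2c_4+\frac{39}8c_2^2$. Therefore
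\[
E_4\leq0.065\,\delta_4+0.646\sqrt{\delta_4}\,\delta_2+0.624\,\delta_2^2\leq\tfrac25\delta_4+\delta_2^2 .
\]
Next, $[M]_5=18c_5+72c_2c_3$, so that by \eqref{cs2}
\[
\omega_5|[M]_5|^2\leq\Big(\sqrt{\tfrac3{14}\delta_5}+\sqrt{\tfrac{12}7\delta_2\delta_3}\Big)^2\leq\tfrac25\delta_5+3.7\,\delta_2\delta_3 .
\]
For $n\geq6$ we use \eqref{J3high}. In \eqref{tail} we take $n_0=5$. Then $b_1=\frac4{63}$ and $b_2=\frac4{143}$, so the tail is at most $(b_1+b_2)(\eps+\eps^2)\leq0.092\,\delta$. Since $\delta_2\leq\frac13$, we have $\frac17\delta_3+0.7\,\delta_2\delta_3\leq\frac25\delta_3$. Adding up, we get $E\leq(0.4+0.092)\delta+\frac32\delta^2+\delta^3$.

\emph{The case $m\geq4$.} Here $E_3\leq\omega_3|[M]_3|^2$ and
\[
E_2=\omega_2|[M]_2|^2-\frac{14m^2-4m-1}{6m(2m+1)}\,\delta_2\leq\omega_2|[M]_2|^2-\tfrac45\delta_2 .
\]
In \eqref{tail} we take $n_0=4$, so that $b_1=3p^2\omega_4$. This equals $\frac9{110}$ for $m=4$ and is at most $\frac{48}{715}$ for $m\geq5$. The binomial theorem gives $\binom{n-1}{2j-1}t^n\leq t^{2j}(1-t)^{1-2j}$, and hence $b_j\leq\beta_j$. By \eqref{ranges}, the tail is at most
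\[
\eps\Big(\sqrt{\tfrac9{110}}+\sqrt{\tfrac9{40}\eps}+\sqrt{\tfrac18}\,\eps\Big)^2\leq0.27\,\delta
\qquad\text{or}\qquad
\eps\Big(\sqrt{\tfrac{48}{715}}+\sqrt{\tfrac38}\,\frac{\sqrt\eps}{1-\sqrt\eps}\Big)^2\leq0.27\,\delta
\]
for $m=4$ or $m\geq5$ respectively. Thus $E\leq J_m-1-\frac45\delta_2+0.27\,\delta$. We conclude by \eqref{Jm}, since $\frac{2m}{15}\leq\frac m3-\frac45$ and $\frac12+\delta+\frac14\delta^2\leq\frac23$.
\end{proof}

\begin{proof}[Proof of the bounds on $\eta_0$, $\eta_1$ and $R$]
The number $\eta^2$ is given by \eqref{eta} with $\rho^\ell$ replaced by $\frac{1+\rho}{1-\rho}$. Since $\rho\frac{1-\rho}{1+\rho}\leq3-2\sqrt2$, we have
\begin{equation}\label{eta1}
\eta_1^2\leq0.1716\,\eta^2 .
\end{equation}
By \eqref{gamma},
\[
\Gamma=\frac{2\kappa^2}m\int_0^1\frac{\rho^2(1-\rho)^{2p-1}}{1+\rho}\,d\rho .
\]
For $m=3$ this equals $\frac{20}3(8\log2-\frac{83}{15})<0.079$. For $m=4$, the inequality $\frac1{1+\rho}\leq1-\frac\rho2$ gives $\Gamma<0.053$. For $m\geq5$ we have $\Gamma\leq m^{-2}\leq0.04$.

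By \eqref{X}, $X(a,\rho a)=1-\xi(a)$, where $[\xi]_{k+1}=\rho(1+\rho+\dots+\rho^{k-1})h_k$ for $k\geq1$. Hence
\begin{equation}\label{xi}
|[\xi]_{k+1}|^2\leq\frac{\rho^2}{1-\rho^2}\,k|h_k|^2,\qquad|[\xi]_{k+1}|^2\leq\frac1k\cdot\frac{\rho^2}{(1-\rho)^2}\,k|h_k|^2 .
\end{equation}

\emph{The case $m=3$.} Here $Y_n=-2[\xi]_n+[\xi^2]_n$. For $n\geq3$, inequalities \eqref{cs1} and \eqref{cs2} give
\[
|Y_n|^2\leq(n+3)\Big(\tfrac23|[\xi]_n|^2+\sum_{i+j=n}|[\xi]_i|^2|[\xi]_j|^2\Big).
\]
By \eqref{xi} and Lemma~\ref{lem:area},
\[
\Sigma(\rho)\leq\frac45\rho^2|h_1|^2+\frac23\cdot\frac{\rho^2}{1-\rho^2}\big(\eps-|h_1|^2\big)+\frac{\eps^2\rho^4}{(1-\rho^2)^2}.
\]
We integrate, using $1+\rho\geq2\sqrt\rho$ in the last term, and find
\[
\eta_0^2\leq\max\big\{\tfrac8{105},\Gamma\big\}\,\eps+\tfrac1{24}\eps^2\leq0.079\,\delta,\qquad
\eta^2\leq\max\big\{\tfrac4{21},\tfrac29\big\}\,\eps+\tfrac{20}{99}\eps^2 .
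\]
So $\eta^2\leq\frac29\delta$, which we insert in \eqref{eta1}. Also $\eta^2\leq0.28\,\eps\leq0.28(4+25\delta)/49$, which gives the bound on $R^2$.

\emph{The case $m\geq4$.} Let $L=-\log(1-z)$. We apply \eqref{cs1} to $\xi^j$, using the first inequality of \eqref{xi} for one factor and the second for the others. The product of the series $\alpha_i$ is $z^{j+1}L^{j-1}/(1-z)$. The coefficients of $L^{j-1}/(1-z)$ are nondecreasing, so
\[
\sum_{j\geq2}\frac1{(j-1)!}\Big[\frac{z^{j+1}L^{j-1}}{1-z}\Big]_n\leq\Big[\frac{z^3(e^L-1)}{1-z}\Big]_n\leq n-2\qquad\text{for }n\geq2 .
\]
In \eqref{cs2} we choose $\Lambda_1=p^2/(m+2)$ and $\Lambda_j=\binom pj^2(j-1)!$ for $j\geq2$. The first factor is then at most $m+n$, and we obtain
\[
\Sigma(\rho)\leq\frac{\eps\rho^2}{1-\rho^2}\sum_{j=1}^p\Lambda_j\Big(\frac{\eps\rho^2}{(1-\rho)^2}\Big)^{j-1}.
\]
Integration gives
\[
\eta_0^2\leq\frac{p\,\beta_1}{m+2}\,\eps+p\sum_{j=2}^p(j-1)!\,\beta_j\,\eps^j ,
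\]
and the same bound for $\eta^2$ with $\beta_j$ replaced by $\binom pj^2/\binom{2p}{2j}\leq1$. For $m=4$ this reads
\[
\eta_0^2\leq\tfrac3{16}\eps+\tfrac{27}{40}\eps^2+\tfrac34\eps^3\leq0.29\,\delta,\qquad\eta^2\leq\tfrac3{10}\eps+\tfrac95\eps^2+6\eps^3\leq0.64\,\delta .
\]
For $m\geq5$ we have $p\sum_{j=2}^p(j-1)!\,\eps^{j-1}\leq p\eps\big(1+\frac{2\eps}{1-p\eps}\big)\leq0.45$ by \eqref{ranges}. Hence
\[
\eta_0^2\leq\Big(\frac{p^2}{2m(m+2)}+0.169\Big)\delta\leq0.08\,m\delta,\qquad\eta^2\leq\big(\tfrac12+0.45\big)\delta\leq0.19\,m\delta .
\]
The bounds on $\eta_1$ follow from \eqref{eta1}.
\end{proof}

\begin{proof}[Proof of the bounds on $S_\ell$ and $P_\ell$]
Let $\ell\in\{0,1\}$. The remainders
\[
\cR=W-1-g-2p\phi,\qquad\cR'=q^{2p}-1-2p\phi
\]
vanish to order $4$ at the origin, and $[W]_n=(n+2p+1)c_n+[\cR]_n$ for $n\geq2$. Since $|W|=|\sqrt W|^2$ and $[\sqrt W]_n=\frac12[W]_n$ for $n=2,3$, Parseval's identity gives
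\[
\big\langle(|W|-1)^2\big\rangle_t\leq\tfrac12|[W]_2|^2t^2+\sum_{n\geq3}|[W]_n|^2t^n .
\]
Put
\[
\sigma_\ell=\frac{4p^2+9}3\,\gamma_{\ell,2},\qquad a_n=\frac{(n+2p+1)^2}{n+1}\,\gamma_{\ell,n}.
\]
Then $a_2\leq2\sigma_\ell$. With $x=n+2m$, formula \eqref{gamma} gives
\[
\frac{a_{n+1}}{a_n}\leq\frac{x^2}{(x-1)^2}\cdot\frac{x-3}{x-2}\cdot\frac{n+1}{x+1}\leq\frac{n+1}x\leq\frac{n+1}{n+6}.
\]
So $a_3\leq\sigma_\ell$, and $3a_n\leq\sigma_\ell$ for $n\geq4$. Using $|z_1+z_2|^2\leq3|z_1|^2+\frac32|z_2|^2$ for the coefficients with $n\geq4$, we obtain
\begin{equation}\label{SP}
S_\ell\leq\sigma_\ell\delta+\tfrac32\|\cR\|_{(\ell)}^2,\qquad P_\ell\leq\sigma_\ell\delta+\tfrac32\|\cR'\|_{(\ell)}^2 .
\end{equation}
Explicitly, $\sigma_0=\frac{(4p^2+9)p}{3m(m+2)(2m+1)}$ and $\sigma_1=\frac3{2m+2}\sigma_0$. Thus $\sigma_0=\frac{10}{63}$ for $m=3$, $\sigma_0=\frac5{24}$ for $m=4$, and $\sigma_0\leq0.051\,m$ for $m\geq5$.

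\emph{The case $m=3$.} From $W=q^5+\frac z5(q^5)'$ we get $[\cR]_n=(1+\frac n5)\sum_{j=2}^5\binom5j[\phi^j]_n$. Let $D=\sum\delta_kz^k$. For $n\geq2j$, inequality \eqref{cs1} and formula \eqref{gamma} give
\[
|[\phi^j]_n|^2\leq\frac{[D^j]_n}{3^j}\binom{n-j-1}{j-1}\leq\frac{[D^j]_n}{3^j}\cdot\frac{(n-3j/2)^{j-1}}{(j-1)!},\qquad
\Big(1+\frac n5\Big)^2\gamma_{\ell,n}\leq\frac{48}{5(n+\ell+2)^4}.
\]
We combine Minkowski's inequality with
\[
\sup_{x>0}\frac{x^k}{(x+c)^4}=\frac{k^k(4-k)^{4-k}}{256\,c^{4-k}},\qquad k=j-1,\quad c=\frac{3j}2+\ell+2,
\]
where $0^0=1$. Since $\delta\leq\frac25$, the result is
\begin{align*}
\|\cR\|_{(0)}&\leq0.3\,\delta+0.163\,\delta^{3/2}+0.081\,\delta^2+0.041\,\delta^{5/2}\leq0.446\,\delta,\\
\|\cR\|_{(1)}&\leq0.229\,\delta+0.141\,\delta^{3/2}+0.077\,\delta^2+0.041\,\delta^{5/2}\leq0.36\,\delta .
\end{align*}
For $j\geq2$ and $n\geq4$ we have $\binom4j\leq\frac13(1+\frac n5)\binom5j$, so $\cR'$ satisfies the same bounds divided by $3$. The first row of the table now follows from \eqref{SP}.

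\emph{The case $m\geq4$.} On the circle $|z|^2=t$,
\[
|\phi|\leq\Big(\delta\sum_{k\geq2}\frac{t^k}{k+1}\Big)^{1/2}\leq\varsigma:=\sqrt{\frac\delta3}\,\log\frac1{1-t}.
\]
Let $Q=(1+\varsigma)^{2p}-1$ and $\nu=2p\sqrt{\delta/3}$. By \eqref{ranges}, $\nu\leq\frac32$. Convexity in $\nu$ and Bernoulli's inequality then give
\[
Q\leq(1-t)^{-\nu}-1\leq\nu t(1-t)^{-3/2}\leq\nu t(1-\rho)^{-3/2}.
\]
The binomial expansion shows that $|\cR'|\leq(p-\frac12)Q|\phi|$ and $|\cR-\cR'|\leq Q|g|$. Since $\langle|\phi|^2\rangle_t\leq\frac19\langle|g|^2\rangle_t$, we get
\[
\|\cR'\|_{(\ell)}\leq\frac{2p-1}6\,\|Qg\|_{(\ell)},\qquad\|\cR\|_{(\ell)}\leq\frac{2p+5}6\,\|Qg\|_{(\ell)} .
\]
Moreover,
\[
\|Qg\|_{(\ell)}^2\leq\nu^2\kappa^2\sum_{k\geq2}\frac{k+1}{m+k+2}\,\B(k+\ell+3,2p-2)\,\delta_k .
\]
The ratio of consecutive weights in this sum is at most $\frac{(k+2)(k+4)}{(k+1)(k+8)}\leq1$, so the largest weight is the one with $k=2$. Hence
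\[
\|\cR\|_{(0)}^2\leq\frac{(2p+5)^2p^2}{3(p+5)(p^2-1)(2p-1)}\,\delta^2 .
\]
The fraction is less than $1.135$ for $m=4$ and less than $0.954$ for $m\geq5$. For $\ell=1$ the bound is multiplied by $\frac5{2p+3}$, and for $\cR'$ it is multiplied by $\big(\frac{2p-1}{2p+5}\big)^2$. The last two rows of the table follow from \eqref{SP}, with $\delta\leq0.15$ and $\delta\leq0.0963$ respectively.
\end{proof}

\end{document}
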